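\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newcommand{\eps}{\varepsilon}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\PP}{\mathbb{P}}

\begin{document}
\title{The exact genus of random graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By Euler's formula, a graph with $n\geq 3$ vertices and $m$ edges has genus at least $\lceil (m-3n+6)/6\rceil$. We prove that, for every fixed $\eps>0$ and every $m\geq n^{3/2+\eps}$, the random graph $G(n,m)$ attains this bound with high probability, and also attains the corresponding bound for the non-orientable genus. The exponent $3/2$ is best possible.

It follows that, in this range, the random graph with $m$ edges and genus at most $g$ is indistinguishable from $G(n,m)$ for every $g$ for which it exists. We also obtain an asymptotic formula for the number of labelled graphs of genus at most $g$ whenever $g\geq n^{3/2+\eps}$. If moreover $g=o(n^2)$, then almost all of these graphs are triangulations.
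\end{abstract}
\maketitle

\section{Introduction}

\subsection{Background and motivation}

The \emph{genus} of a graph is the least number of handles that must be added to the sphere before the graph can be drawn without crossings. The \emph{non-orientable genus} is defined in the same way with crosscaps. Let $\mathcal S^g(n,m)$ be the set of graphs on $[n]$ with $m$ edges and genus at most $g$, and let $S_g(n,m)$ be a uniformly random member. We write $S_g(n)$ when the number of edges is unrestricted, and $G(n,m)$ and $G(n,p)$ for the Erd\H os--R\'enyi random graphs.

Dowden, Kang and Spr\"ussel~\cite{DKS} described the evolution of $S_g(n,m)$ for constant $g$, and observed that the value of $g$ has little effect. They ended by asking what happens when $g$ grows with $n$, and what the typical genus of $G(n,m)$ is. The two questions are linked, because the genus of $G(n,m)$ marks the point at which the surface ceases to be a constraint.

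For a graph with $n\geq 3$ vertices and $m$ edges, Euler's formula gives
\begin{equation}\label{euler}
\text{genus}\geq\left\lceil\frac{m-3n+6}{6}\right\rceil,
\qquad
\text{non-orientable genus}\geq\left\lceil\frac{m-3n+6}{3}\right\rceil .
\end{equation}
That $K_n$ attains the first bound is the Map Colour Theorem of Ringel and Youngs~\cite{RY}. Exact values have since been found for other highly structured families (see~\cite{MT,Sun}).

For random graphs, the earlier results are asymptotic. Archdeacon and Grable~\cite{AG} and R\"odl and Thomas~\cite{RT} showed that the genus of $G(n,m)$ is usually $(1+o(1))m/6$ when $m\gg n^{3/2}$, and the latter also treated sparser graphs. Dowden, Kang and Krivelevich~\cite{DKK} dealt with the sparsest ranges, and Jing and Mohar~\cite{JM} approximated the genus of arbitrary dense graphs. For $g\gg n^{3/2}$, McDiarmid and Saller~\cite{MS1,MS2} found the logarithm of the number of graphs of genus at most $g$ asymptotically. They also showed that, for $n^{3/2}\ll g\leq n^2/24$, all but a vanishing proportion of the faces of $S_g(n)$ are triangles.

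In this paper we determine the genus of $G(n,m)$ exactly, and we do so down to the optimal exponent.

\subsection{Main results}

An event holds \emph{with overwhelming probability} (wop) if it fails with probability $n^{-\omega(1)}$. We put $N=\binom n2$.

\begin{Theorem}\label{main}
Let $\eps>0$ be a constant, and let $n^{3/2+\eps}\leq m\leq N$. Then wop $G(n,m)$ has
\[
\text{genus }\left\lceil\frac{m-3n+6}{6}\right\rceil
\quad\text{and non-orientable genus }\left\lceil\frac{m-3n+6}{3}\right\rceil ,
\]
and each is attained by an embedding with at most one non-triangular face. The same holds for $G(n,p)$ with $p\geq n^{-1/2+\eps}$, where $m$ is now its number of edges.
\end{Theorem}

The exponent $3/2$ cannot be lowered, as Table~\ref{tab} shows. The failure probability is uniform in $m$. So, with high probability, the genus of the random graph process rises by one at exactly every sixth step, from $n^{3/2+\eps}$ edges until the graph is complete. The last step is the Ringel--Youngs theorem for large $n$, which our proof does not use.

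\begin{table}[ht]
\caption{The typical genus of $G(n,m)$.}\label{tab}
\renewcommand{\arraystretch}{1.4}
\begin{tabular}{|c||c|c|}
\hline
Range of $m$ & Genus & Source\\
\hline\hline
$n^{4/3}\ll m\ll n^{3/2}$ & $(1+o(1))m/4$ & \cite{RT}\\ \hline
$m\gg n^{3/2}$ & $(1+o(1))m/6$ & \cite{AG,RT}\\ \hline
$m\geq n^{3/2+\eps}$ & exactly $\lceil (m-3n+6)/6\rceil$ & Theorem~\ref{main}\\ \hline
\end{tabular}
\end{table}

This settles the evolution of $S_g(n,m)$ in the same range, for every function $g$. As $g$ increases, the class jumps in a single step from containing no graph to containing almost every graph.

\begin{Theorem}\label{evolution}
Let $\eps>0$ be a constant, let $n^{3/2+\eps}\leq m\leq N$, and let $g=g(n)$ be arbitrary. Then
\[
|\mathcal S^g(n,m)|=
\begin{cases}
0&\text{if } m>3n-6+6g,\\
(1-n^{-\omega(1)})\binom Nm&\text{if } m\leq 3n-6+6g.
\end{cases}
\]
In the second case, the total variation distance between $S_g(n,m)$ and $G(n,m)$ is $n^{-\omega(1)}$.
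\end{Theorem}

We also obtain the number of graphs of given genus itself, and not only its logarithm.

\begin{Theorem}\label{count}
Let $\eps>0$ be a constant, and let $g=g(n)\geq n^{3/2+\eps}$. Then the number of graphs on $[n]$ with genus at most $g$ is
\[
(1-n^{-\omega(1)})\sum_{m\leq 3n-6+6g}\binom Nm .
\]
If also $g=o(n^2)$, then this is $(1+o(1))\binom{N}{3n-6+6g}$, and with high probability $S_g(n)$ triangulates the orientable surface of genus $g$.
\end{Theorem}

\subsection{Techniques and outline of the paper}

To triangulate an orientable surface with a graph, we must partition its $2m$ directed edges into directed triangles, so that the triangles at each vertex close up into a single cycle. Approximate partitions come from hypergraph matching theorems, as in~\cite{AG,RT,JM}. The difficulty is to dispose of the remainder.

The usual tool is absorption~\cite{RRS,BKLO}, which uses many small gadgets that can each be triangulated in two ways. The two triangulations together form a closed surface, so such a gadget has about three edges per vertex. This approach therefore meets a barrier at $p=n^{-1/3}$. That is also the exponent reached by Delcourt, Kelly and Postle~\cite{DKP} for triangle decompositions of random graphs, although the fractional problem has been solved down to the exponent $1/2$~\cite{JS,Tran}. We use instead very large gadgets, which we call \emph{trades}. There are three main ideas.

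First, a trade comes from the pigeonhole principle, in the spirit of Beck's partial colouring method~\cite{Beck}. We approximately decompose exponentially many variants of one random digraph. Two of the decompositions leave the same remainder, and so their difference is exact. Any prescribed remainder can then be grafted onto this difference. As in~\cite{BKLO}, the grafting follows an Euler tour.

Secondly, the resulting random trade is \emph{spread} in the sense of~\cite{FKNP}. Spread distributions were used for designs in~\cite{SSS}. We adapt the proof of Park and Pham~\cite{PP} to show that a random set of edge-disjoint triangles, which we call a \emph{pool}, contains one side of a trade.

Thirdly, the pool must be independent of the remainder that it absorbs. We therefore split the graph into parts, and absorb the remainder of each part with the pool of the next, cyclically. Each pool triangle carries a random \emph{position} at each corner, and these positions are what make the triangles at a vertex form a single cycle.

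Section~\ref{prelim} contains the definitions and key lemmas. We deduce Theorem~\ref{main} in Section~\ref{genussect}, and Theorems~\ref{evolution} and~\ref{count} in Section~\ref{countsect}. The key lemmas are proved in Sections~\ref{packsect}--\ref{poolsect}, and Section~\ref{discussion} discusses open questions.

\section{Preliminaries}\label{prelim}

\subsection{Notation and definitions}

We may assume that $\eps\leq 1/10$ and that $n$ is large. Put $\eta=\eps/10^5$ and $\delta=\eta/20$, and let $\ell$ be the least odd integer with $\ell\geq1/\delta$. Implicit constants depend only on $\eps$, as does $C$, whose value may change from line to line.

A \emph{density} is a number $q$ with $n^{-1/2+\eps/2}\leq q\leq n^{-1/3}$, so that $nq^2\geq n^\eps$. A graph on $[n]$ is \emph{thin} if its maximum degree is $O(n^{2/3})$. A \emph{$q$-random graph outside $F$} contains each pair that is not an edge of $F$ independently with probability $q$. For a set $B$ of directed edges, $N_B(v)$ is the neighbourhood of $v$ in the underlying graph. Permutations are composed from right to left, and we use Chernoff's bound without comment.

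\begin{Definition}
An \emph{arc} $xy$ is an ordered pair of distinct vertices. Each edge of a graph carries two arcs. A \emph{face} is a directed cycle $(x_1,\dots,x_k)$ with $k\geq3$, and a \emph{triangle} is a face of length $3$. A \emph{complex} is a set of arc-disjoint faces. Three consecutive vertices $x,v,y$ of a face form a \emph{corner} at $v$.

Given a complex in a graph $\Gamma$, the \emph{link} of $v$ is the digraph on $N_\Gamma(v)$ with $x\to y$ for each corner $x,v,y$. Its components are \emph{link cycles} and \emph{link paths}, where an isolated vertex counts as a path.
\end{Definition}

Suppose that $\Gamma$ is connected, that the complex covers every arc of $\Gamma$, and that every link is a single cycle. Then the complex is the set of faces of a cellular embedding of $\Gamma$ in an orientable surface~\cite[Section~3.2]{MT}.

\begin{Definition}
A \emph{boundary} is a pair $(L,\sigma)$, where $L$ is a set of arcs and $\sigma$ is a permutation of $L$ that sends each arc entering a vertex to an arc leaving that vertex. It is \emph{divisible} if $3$ divides $|L|$ and $\sgn\sigma=(-1)^{|L|}$.

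In the boundary of a complex in $\Gamma$, the set $L$ consists of the uncovered arcs of $\Gamma$, and $\sigma(xv)=vy$ whenever a link path at $v$ runs from $y$ to $x$.
\end{Definition}

\begin{Definition}\label{deftrade}
A \emph{trade} for $(L,\sigma)$ is a pair $(T,T')$ of complexes of triangles such that
\begin{itemize}
\item the triangles of $T$ share no edge with each other or with $L$;
\item $T'$ covers exactly the arcs of $T$ and the arcs of $L$;
\item no triangle of $T'$ has two arcs in $L$.
\end{itemize}
Let $\varphi$ send each arc to its successor in $T'$. Let $\psi$ send each arc of $T$ to its successor in $T$, and agree with $\sigma$ on $L$. Then $\psi^{-1}\varphi$ restricts to a permutation $\pi_v$ of the arcs entering $v$.

We identify each corner of $T$ at $v$ with its arc entering $v$. Deleting the arcs of $L$ from the cycles of $\pi_v$ then gives a permutation $\tau_v$ of these corners. No cycle disappears, because $a\in L$ implies $\pi_v(a)\notin L$. The trade is \emph{even} if every $\tau_v$ is even.
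\end{Definition}

\begin{Definition}
Let $Z=n^5$. A \emph{positioned triangle} is a triangle with a \emph{position} from $[Z]$ at each of its corners. A set $T$ of positioned triangles \emph{absorbs} $(L,\sigma)$ if there is a trade $(T,T')$ with the following property. For each $v$, the set of corners of $T$ at $v$ is non-empty, their positions are distinct, and $\zeta_v\tau_v$ is a single cycle. Here $\zeta_v$ sends each corner to the one with the next larger position, and the last corner to the first.
\end{Definition}

\begin{Definition}
Let $R$ be a $q'$-random graph outside $F$, where $q\leq q'\leq 1.1q$. Mark each positioned triangle of $R$ independently with probability $1/(nq^2Z^3)$. The marked triangles that share no edge with any other marked triangle form a \emph{$q$-pool outside $F$}.
\end{Definition}

\subsection{Key lemmas}

We begin with three elementary facts.

\begin{Lemma}\label{divisible}
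Let $\cK$ be a complex in $\Gamma$ with $c$ link cycles in total, and let $\xi=\sum_{f\in\cK}(|f|-3)$. If $e(\Gamma)+\xi+3c\equiv0\pmod 6$, then the boundary of $\cK$ is divisible.
\end{Lemma}
\begin{proof}
Since $3|\cK|+\xi+|L|=2e(\Gamma)$, we have $3\mid|L|$. Let $\alpha$ reverse each arc of $\Gamma$. Let $\psi$ be the successor permutation of $\cK$, extended by $\sigma$. The cycles of $\psi\alpha$ correspond to the link components, of which there are $c+|L|$. Comparing signs gives
$(-1)^{c+|L|}=(-1)^{\xi}\sgn(\sigma)(-1)^{e(\Gamma)}$,
and so $\sgn\sigma=(-1)^{|L|}$.
\end{proof}

\begin{Lemma}\label{signs}
Every trade for a divisible boundary satisfies $\prod_v\sgn\tau_v=1$.
\end{Lemma}
\begin{proof}
The permutations $\tau_v$ and $\pi_v$ have equally many cycles, so $\sgn\tau_v=(-1)^{d_L^-(v)}\sgn\pi_v$. Since $3$-cycles are even, $\prod_v\sgn\pi_v=\sgn(\psi^{-1}\varphi)=\sgn\sigma=(-1)^{|L|}$.
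\end{proof}

\begin{Lemma}\label{merge}
Let $(L,\sigma)$ be the restriction of the boundary of $\cK$ to a $\sigma$-invariant set of arcs. Suppose that $T\subseteq\cK$ absorbs $(L,\sigma)$, and that at each vertex the corners of $T$ lie on one link cycle, in the cyclic order of their positions.

Then replacing $T$ by $T'$ covers $L$. At each vertex, it joins this cycle and all the link paths corresponding to $L$ into a single cycle, in which each of these paths is a segment. The other link components do not change.
\end{Lemma}
\begin{proof}
Follow the new link at $v$ from an entering arc $a$ of $T$ or $L$. It first moves to $\varphi(a)$. If $\varphi(a)\in L$, it then runs along an old link path to $\pi_v(a)$. Otherwise it runs along the old cycle, from the corner $\pi_v(a)$ to the corner $\zeta_v\pi_v(a)$. So the corners of $T$ are visited in the order given by $\zeta_v\tau_v$, which is a single cycle. Every path is visited too, since every cycle of $\pi_v$ contains a corner of $T$.
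\end{proof}

The next lemma provides approximate decompositions that create no link cycles.

\begin{Lemma}\label{packing}
Let $0<\gamma\leq\eps/5$ be a constant, let $q$ be a density, and let $\cK_0$ be a complex in a thin graph $F$. Let $B$ be a set of arcs of $F$, none covered by $\cK_0$, such that for all $v$
\[
d_B^\pm(v)\leq nq/10\qquad\text{and}\qquad|d_B^+(v)-d_B^-(v)|\leq n^{1-\gamma}q .
\]
Let $O$ be a random set of arcs on the pairs outside $F$, where each arc is present with probability $q$ and different pairs are independent. Mark each triangle on $[n]$ independently with probability $n^{5\gamma}/(nq^2)$.

Then wop $O\cup B$ contains a complex of marked triangles that creates no new link cycle when added to $\cK_0$, and that covers all but at most $n^{1-\gamma/1000}q$ of the arcs of $O\cup B$ at each vertex.
\end{Lemma}

We need two kinds of small gadget. An \emph{ear} with roots $a,b$ is a new vertex joined to both roots, and its \emph{base} is $\{a,b\}$. A \emph{fan} with distinct roots $v,a,b$ is a path $au_1\cdots u_\ell b$ whose new vertices $u_j$ are all joined to $v$. Its \emph{bases} are $\{v,a\}$ and $\{v,b\}$.

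\begin{Lemma}\label{gadgets}
Let $q$ be a density and let $F$ be thin. Consider a list of ears, or a list of fans, with prescribed roots. Suppose that each vertex is a root at most $n^{1-\eta/2}q$ times, and that each pair is a base at most once. Then wop a $q$-random graph outside $F$ contains edge-disjoint copies of all of them.
\end{Lemma}

The last lemma is the heart of the paper.

\begin{Lemma}\label{pool}
Let $q$ and $q_0=n^{-2\eta}q$ be densities, and let $(L,\sigma)$ be a divisible boundary whose arcs lie in a thin graph $F$. Suppose that $L$ is a connected digraph on the whole of $[n]$, with all out-degrees at most $nq_0/\log n$. Then, with probability at least $1/2$, a $q$-pool outside $F$ contains a set that absorbs $(L,\sigma)$.
\end{Lemma}

We shall use three published results. The first is the case $r=3$, $\delta=1/2$ of the theorem of Ehard, Glock and Joos on pseudorandom matchings.

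\begin{Theorem}[\cite{EGJ}]\label{EGJ}
Let $\Delta$ be large and $\beta=1/900$. Let $\mathcal H$ be a $3$-uniform hypergraph with maximum degree at most $\Delta$, codegrees at most $\Delta^{1/2}$, and at most $\exp(\Delta^{\beta^2})$ edges. Given at most $\exp(\Delta^{\beta^2})$ sets $E\subseteq E(\mathcal H)$, each of size at least $\Delta^{3/2}$, there is a matching that contains $(1\pm\Delta^{-\beta})|E|/\Delta$ edges from each of them.
\end{Theorem}

\begin{Theorem}[Kim and Vu~\cite{KV}]\label{KV}
Let $Y$ be a multilinear polynomial of bounded degree $k$, with non-negative coefficients, in at most $n^2$ independent Bernoulli variables. Let $E'$ be the largest expectation of a partial derivative of $Y$ of order at least $1$, and let $E=\max(\mathbb EY,E')$. Then wop $|Y-\mathbb EY|=O(\sqrt{EE'}\log^{2k}n)$.
\end{Theorem}

\begin{Theorem}[Haxell~\cite{Hax}]\label{Hax}
If the vertices of a graph with maximum degree at most $\Delta$ are partitioned into classes of size at least $2\Delta$, then some independent set meets every class.
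\end{Theorem}

\section{The genus: proof of Theorem~\ref{main}}\label{genussect}

We prove the following more precise statement.

\begin{Proposition}\label{faces}
Let $n^{-1/2+\eps}\leq p\leq1$ and $G=G(n,p)$. Then wop the following holds whenever $r\in\{0,\dots,5\}$ and $h\in\{0,1,2\}$ satisfy
\begin{equation}\label{cong}
e(G)+r-3n+6\equiv3h\pmod 6 .
\end{equation}
The graph $G$ has a cellular embedding in which one face has length $3+r$ and all the others are triangles, and the surface is orientable if and only if $h=0$.
\end{Proposition}

\begin{proof}
\emph{(i) Splitting the graph.}
Let $K=3\lceil pn^{1/2-\eps}\rceil$ and $\rho=p/K$, so that $\frac16n^{-1/2+\eps}\leq\rho\leq\frac13n^{-1/2+\eps}$. We generate $G$ by putting each pair, independently, into each of $K$ disjoint \emph{parts} with probability $\rho$. Each part is divided into colours, and a pair receives them with the following probabilities:
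\begin{itemize}
\item $\lceil\log^2n\rceil$ \emph{pool} colours, each with probability $q=n^{-3\eta}\rho$;
\item an \emph{ear} colour, with probability $n^{-2\eta}\rho$;
\item a \emph{fan} colour, with probability $n^{-\eta}\rho$;
\item a \emph{spare} colour, with probability $n^{-6\eta}\rho$;
\item a \emph{bulk} colour, with the remaining probability $(1-o(1))\rho$.
\end{itemize}
All these numbers are densities, and wop every part is thin. We never condition on more than three parts at once. Given some colour classes from these parts, any other class is a random graph outside the revealed edges, with its probability multiplied by $1+O(\rho)$.

\emph{(ii) A complex in each part.}
Fix $i\in[K]$, and reveal part $i$ alone, one colour at a time. Each pool colour gives a $q$-pool. Let $W_i$ be the union of these pools, which is a set of edge-disjoint triangles.

By Lemma~\ref{gadgets}, we can attach an ear in the ear colour to every arc $xy$ of $W_i$. If $w$ is the new vertex of this ear, we add the triangle $(y,x,w)$. Each corner of $W_i$ at $v$ is now the middle step of a link path with three steps. List these paths in order of position, breaking ties arbitrarily.

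Whenever one of these paths ends at $a$ and the next starts at $b$, we take a fan with roots $v,a,b$ in the fan colour, again by Lemma~\ref{gadgets}. Writing $u_0=a$ and $u_{\ell+1}=b$, we add the triangles $(u_j,v,u_{j+1})$ for $0\leq j\leq\ell$. If $i=K$, we also join the last path to the first.

The hypotheses of Lemma~\ref{gadgets} hold wop, because the pool colours together have maximum degree $O(n^{1-3\eta}\rho\log^2n)$ and the ear colour has maximum degree $O(n^{1-2\eta}\rho)$. Each link component created at a new vertex of an ear or fan involves an edge that is covered only once, and so it is a path. Hence our complex has the following property.
\begin{quote}
$(*)$ At each vertex, the corners of $W_i$ lie on one link component, in order of position. This component is a path if $i<K$ and a cycle if $i=K$. There are no other link cycles.
\end{quote}

Now apply Lemma~\ref{packing} with $\gamma=6000\eta$. We take $F$ to be the non-bulk edges of the part, $O$ to be all the arcs of the bulk colour, and $B$ to be the uncovered arcs of the pool, ear and fan colours. Note that $d_B^+(v)=d_B^-(v)=o(n\rho)$. Wop we obtain a complex $\cK_i$ that still satisfies $(*)$ and, apart from the spare colour, leaves $O(n^{1-6\eta}\rho)$ uncovered arcs at each vertex. The construction of $\cK_i$ has used only part $i$ and its marks.

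\emph{(iii) The boundaries.}
Wop each spare graph has maximum degree $O(n^{1-6\eta}\rho)$, and stays connected when any $50$ edges are deleted. Wop it also contains vertex-disjoint copies of $C_3,\dots,C_8$ and of two $K_5$'s. This follows from Theorem~\ref{KV}, as no subgraph of their union has more than twice as many edges as vertices. Fix these copies in part $K$, and fix five spare edges in each other part.

Let $j_0=0$ and $j_1,\dots,j_{K-1}\in\{0,\dots,5\}$. For each $i<K$, move the first $j_i$ of the five fixed edges from part $i$ to part $i+1$. In part $K$, add the cycle of length $3+r$ to $\cK_K$ as a face. In each of $h$ copies of $K_5$, add a pentagon to $\cK_K$ as a face and delete its five chords. These faces create no link cycles. Call the resulting graphs $\Gamma_1,\dots,\Gamma_K$, and let $(L_i,\sigma_i)$ be the boundary of $\cK_i$ in $\Gamma_i$.

Each $L_i$ is connected and spanning, and has out-degrees $O(n^{1-6\eta}\rho)$. This is less than $nq_0/\log n$, where $q_0=n^{-5\eta}\rho$. Moreover, $(L_i,\sigma_i)$ has only boundedly many versions, according to the values of $j_{i-1},j_i,r,h$, and each version is determined by parts $i-1$ and $i$ (by part $1$ alone if $i=1$).

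Fix $i$ and a version. Condition on these parts and their marks, and suppose that the version is divisible. Reveal the pools of part $i+1$ one at a time, where part $K+1$ means part $1$. Since $K\geq3$, this is a new part. By Lemma~\ref{pool}, as long as the revealed graph is thin, each pool absorbs the boundary with conditional probability at least $1/2$. There are $\lceil\log^2n\rceil$ pools. So wop, for every $i$ and every divisible version, $W_{i+1}$ contains a set that absorbs $(L_i,\sigma_i)$.

\emph{(iv) Closing the surface.}
Given $r$ and $h$ satisfying~\eqref{cong}, choose $j_1,\dots,j_{K-1}$ in turn so that $6\mid e(\Gamma_i)$ for all $i<K$. By Lemma~\ref{divisible}, the first $K-1$ boundaries are divisible, and so they are absorbed. In particular $W_K$ has a corner at every vertex, so $\cK_K$ has exactly $n$ link cycles. For $\cK_K$ we have $\xi=r+2h$ and $e(\Gamma_K)\equiv e(G)-5h\pmod6$. Hence~\eqref{cong} and Lemma~\ref{divisible} show that the last boundary is divisible too.

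Start with $\cK_1\cup\dots\cup\cK_K$, which has one link cycle at each vertex. Apply Lemma~\ref{merge} to $L_{K-1},L_{K-2},\dots,L_1$, and finally to $L_K$. The first application is allowed by $(*)$. When $L_i$ is absorbed, with $i<K$, the link path carrying the corners of $W_i$ becomes a segment of the cycle, and so the next application is allowed too. Each application changes only the cycles and the paths being absorbed, so the other boundaries are unaffected.

In the end every arc is covered and every link is a single cycle. This gives an orientable embedding of $G$ without the $5h$ chords. Finally, replace each of the $h$ pentagons $(x_1,\dots,x_5)$ by the five triangles $x_ix_{i+1}x_{i+3}$, with indices modulo $5$. These form a M\"obius band that has the pentagon as its boundary and uses exactly the five chords.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By Euler's formula, the embedding in Proposition~\ref{faces} has Euler genus $(m+r-3n+6)/3$, where $m=e(G)$. For the genus, take $h=0$ and the unique $r$ satisfying~\eqref{cong}. For the non-orientable genus, take $r\leq2$ with $3\mid m+r$, and then the unique $h\in\{1,2\}$ satisfying~\eqref{cong}. In both cases we meet the bound~\eqref{euler}.

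This proves the theorem for $G(n,p)$, uniformly in $p$. If $p=m/N$, then $G(n,p)$ has exactly $m$ edges with probability at least $1/(N+1)$, and so the result for $G(n,m)$ follows.
\end{proof}

\section{Counting: proofs of Theorems~\ref{evolution} and~\ref{count}}\label{countsect}

\begin{proof}[Proof of Theorem~\ref{evolution}]
The first case is~\eqref{euler}. In the second case, $\lceil(m-3n+6)/6\rceil\leq g$, so Theorem~\ref{main} shows that wop $G(n,m)\in\mathcal S^g(n,m)$. Conditioning $G(n,m)$ on this event gives $S_g(n,m)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{count}]
The sum is an upper bound by~\eqref{euler}. Let $m_0=\lceil n^{3/2+\eps}\rceil$, and note that $2m_0\leq 3n-6+6g$. For $m\leq2m_0$, we have
\[
\binom Nm\Big/\binom N{m+1}=\frac{m+1}{N-m}\leq\frac12 .
\]
So the terms with $m<m_0$ make up at most a fraction $2^{1-m_0}$ of the sum. Theorem~\ref{evolution} applies to all the other terms.

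If $g=o(n^2)$, then the displayed ratio is $o(1)$ throughout the sum, and so the last term dominates. Thus with high probability $S_g(n)$ has $3n-6+6g$ edges, and it is then a triangulation by Euler's formula.
\end{proof}

\section{Packings: proofs of Lemmas~\ref{packing} and~\ref{gadgets}}\label{packsect}

\begin{proof}[Proof of Lemma~\ref{packing}]
Let $k=\lceil n^\gamma\rceil$. For each $v$, consider the link of $\cK_0$ in the complete graph, and give its components independent uniform labels from $[k]$. Let $\lambda_v(x)$ be the label of the component containing $x$. A triangle is \emph{increasing} if each of its corners $x,v,y$ satisfies $\lambda_v(y)=\lambda_v(x)+1$. Adding increasing triangles cannot create a link cycle, since the labels would have to increase all the way round it.

A \emph{candidate} is a triangle of $O\cup B$ with at most one arc in $B$. Let $b(v)=d_B^+(v)/(nq)$, and let $\bar b$ be the average of $b$. A candidate $(x,y,z)$ has weight $w=1$ if it has an arc in $B$, and otherwise
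\[
w=1-b(x)-b(y)-b(z)+\bar b\in[0.7,1.1].
\]
Select each candidate independently with probability $k^4w/(nq^2)$. This is less than the marking probability, so we may arrange that only marked triangles are selected. Let $\mathcal H$ be the hypergraph whose vertices are the arcs of $O\cup B$ and whose edges are the selected increasing candidates. Its codegrees are at most $1$.

Fix an arc $xy$ and condition on its presence. Let $\Sigma$ be the expected total weight of the candidates containing it, divided by $nq^2$. If $xy\in B$, then $\Sigma=1+O(n^{-1/3})$. If $xy\in O$, then the candidates with no arc in $B$ contribute $1-b(x)-b(y)+O(n^{-1/3})$, and the others contribute
\[
\frac{|N_B^+(y)\setminus N_F(x)|+|N_B^-(x)\setminus N_F(y)|}{nq}.
\]
Hence $\Sigma\leq1+O(n^{-\gamma})$ always. Also $\Sigma\geq1-O(n^{-\gamma})$ unless $\{x,y\}$ is \emph{crowded}, meaning that it lies outside $F$ and
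\[
|N_B(y)\cap N_F(x)|+|N_B(x)\cap N_F(y)|>n^{1-\gamma}q .
\]
By double-counting, each vertex is in $O(n^{2/3+\gamma})=O(n^{1-\gamma})$ crowded pairs.

Now condition also on $\lambda_x(y)$ and $\lambda_y(x)$. If the arc $zx$ is not covered by $\cK_0$, then $z$ is the last vertex of its link path at $x$, so different such $z$ lie in different components. The corresponding statement holds at $y$. Also, every corner of a candidate involves a pair outside $F$, and so involves two different components. It follows that the events $(x,y,z)\in\mathcal H$ are independent for different $z$. A candidate is increasing with probability $(k-1)/k^4$ if $\lambda_x(y)>1$ and $\lambda_y(x)<k$, and with probability $0$ otherwise.

Call $xy$ \emph{ordinary} if these two inequalities hold and its pair is not crowded. Then wop every arc has degree at most $\Delta=k+k^{2/3}$ in $\mathcal H$, and every ordinary arc has degree at least $k-k^{2/3}$. By the same independence, wop only $O(n^{1-\gamma}q)$ of the arcs leaving each vertex are not ordinary. Wop we also have $d^+(v)=\Theta(nq)$ and $d^-(v)=d^+(v)+O(n^{1-\gamma}q)$ for all $v$, where the degrees are taken in $O\cup B$.

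Apply Theorem~\ref{EGJ} to the $n$ sets $E_v=\{t\in\mathcal H:v\in t\}$. Since
\[
|E_v|\geq\bigl(d^+(v)-O(n^{1-\gamma}q)\bigr)(k-k^{2/3}),
\]
the matching has at least $d^+(v)-O(n^{1-\gamma/900}q)$ triangles at $v$. Each of them covers one arc entering $v$ and one arc leaving $v$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{gadgets}]
Let each gadget have $u$ new vertices and $e$ edges, and let $\mu=n^uq^e$. A \emph{placement} is a gadget from the list together with distinct non-root images for its new vertices, such that no edge lands in $F$. Each gadget has $(1-o(1))n^u$ placements. We claim that, for every non-empty set $I$ of pairs,
\begin{equation}\label{load}
\text{the number of placements containing $I$ is }O(n^{u-\eta/2}q^{|I|}).
\end{equation}

There are $O(1)$ ways to decide which edges of the gadget land on $I$, and how. Divide these edges into \emph{pieces}, two edges being in the same piece if they are connected through new vertices. For a piece $P$ with $u_P$ new vertices and $e_P$ edges, put $\phi(P)=n^{u_P}q^{e_P}$. The new vertices outside the pieces can be placed in at most $n^{u-\sum u_P}$ ways. So it suffices to show, for every piece, that $\phi(P)\geq1$ and that $O(n^{-\eta/2}\phi(P))$ gadgets have roots compatible with it. There are four cases.
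\begin{itemize}
\item If $P$ meets no root, then $\phi(P)\geq n^2q$, and the list has at most $n^{2-\eta/2}q$ members.
\item If $P$ meets one root, then $e_P\leq2u_P-1$ and $\phi(P)\geq nq$, while at most $n^{1-\eta/2}q$ gadgets are compatible.
\item If the roots met by $P$ form a base, then $e_P\leq2u_P$ and $\phi(P)\geq nq^2\geq n^\eps$, while at most one gadget is compatible.
\item Otherwise $P$ contains the whole path of a fan, and $\phi(P)\geq(nq^2)^\ell q\geq n^3$.
\end{itemize}
This proves~\eqref{load}.

By~\eqref{load} and Theorem~\ref{KV}, wop each gadget has at least $\mu/2$ placements in the random graph. For a fixed pair $f$, apply Theorem~\ref{KV} to the number of placements that contain $f$ and have all their other edges in the random graph. By~\eqref{load}, wop this number is $o(\mu)$. Now join two placements in the random graph if they share an edge, and apply Theorem~\ref{Hax}.
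\end{proof}

\section{Spread trades}\label{tradesect}

In this section we construct trades in the complete graph. In the next section we find one inside the pool.

\begin{Lemma}\label{spread}
Let $q,q_0,F$ and $(L,\sigma)$ be as in Lemma~\ref{pool}, and let $R\subseteq F$ have maximum degree at most $2nq$. Then there is a random even trade $(T,T')$ for $(L,\sigma)$ such that, if $A$ is the graph formed by the edges of $T$, then
\begin{enumerate}
\item[(a)] $A$ and $F$ are edge-disjoint;
\item[(b)] $|N_A(x)\cap N_{A\cup R}(y)|\leq nq^2$ for all $x\neq y$;
\item[(c)] $\PP[S\subseteq T]\leq(n^\eta q_0/n)^{|S|}$ for every set $S$ of triangles.
\end{enumerate}
\end{Lemma}

\begin{proof}[Sketch of proof]
We choose $M$ long random cycles, called rims, and split the arcs of each into two classes. For each of the $2^M$ ways of choosing one class from every rim, we approximately decompose the union of these classes with a fixed random digraph. There are only $e^{o(M)}$ possible remainders. So two decompositions have the same remainder while differing on many rims, and they cover exactly the same arcs away from those rims.

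We then cut $L$ into short closed trails, and join each trail to one of these rims by a triangulated annulus. The surplus rims are capped off, and some of the caps are used to correct the signs. Apart from a small proportion, the vertices that we add have at most two earlier neighbours, and this gives~(c).
\end{proof}

The full proof occupies the rest of the section. Put
\[
d=nq_0,\qquad D=nq_0^2,\qquad M=\lfloor nd/(200\ell)\rfloor .
\]

\subsection{Polygons and collars}

A \emph{polygon} is a closed directed trail $Q=(a_1,\dots,a_{12})$, whose vertices may repeat. A \emph{rim} is a cycle $x_0x_1\cdots x_{12\ell-1}$, with indices modulo $12\ell$. Its \emph{$i$th segment}, for $1\leq i\leq12$, is the path $y_0\cdots y_\ell$ with $y_j=x_{(i-1)\ell+j}$. The ends of the segments are the \emph{apexes}.

For $0\leq j<\ell$, we put the arc $y_jy_{j+1}$ into a set $C^1$ if $j$ is even, and we put the arc $y_{j+1}y_j$ into a set $C^0$ if $j$ is odd. Thus each edge of the rim gets one direction and one class.

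The \emph{collar} between $Q$ and the rim adds the following \emph{spokes} for each segment: $a_iy_j$ for even $j$, and $y_ja_i$ for odd $j$, where $0\leq j\leq\ell$. It contains two complexes:
\begin{align*}
\mathcal C^1&=\{(a_i,y_j,y_{j+1}):j<\ell\text{ even}\},\\
\mathcal C^0&=\{(a_i,y_{j+1},y_j):j<\ell\text{ odd}\}\cup\{(a_i,a_{i+1},x_{i\ell})\},
\end{align*}
with $i$ ranging over $1,\dots,12$. Since $\ell$ is odd,
\begin{equation}\label{collar}
\begin{aligned}
&\mathcal C^1\text{ covers exactly the spokes and }C^1,\\
&\mathcal C^0\text{ covers exactly the spokes, $C^0$ and }Q.
\end{aligned}
\end{equation}

We use two sources of polygons. A \emph{bouquet} with \emph{hub} $z$ consists of four triangles $(z,u_i,u_i')$ with eight further vertices. Its arcs form the polygon $(z,u_1,u_1',z,u_2,u_2',\dots,u_4')$.

The second source is $L$. Let $v_0v_1\cdots v_{3t}$, with $v_{3t}=v_0$, be an Euler tour of $L$. For $0<j<t$, we join $a=v_{2j}$ to $b=v_{3t-j}$ by a \emph{rung}, which consists of the triangles
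\[
(a,w,y),\qquad(w,w',y'),\qquad(w',b,y'')
\]
with five new vertices. Its arcs form a forward trail $aww'b$ and a backward trail $by''w'y'wya$. Rungs $0$ and $t$ are empty.

For $1\leq j\leq t$, follow $v_{2j-2}v_{2j-1}v_{2j}$, then rung $j$ forwards, then the arc $v_{3t-j}v_{3t-j+1}$, and then rung $j-1$ backwards. This closed trail has length $12$, except that the first has length $6$ and the last has length $9$. We pad these two with two triangles and one triangle respectively, each attached at a vertex of the tour and having two new vertices. We call the rungs and the padding the \emph{ladder}. The arcs of $L$ and of the ladder are now partitioned into $t=o(M)$ polygons.

\subsection{The random construction}

The \emph{current graph} consists of $F$ and all the pairs used or reserved so far. The construction may abort in Steps 1 and 2, but wop it does not.

\emph{Step 1: the rims.}
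Choose $M$ rims in turn, each uniformly among those that share no edge with the current graph. Abort if a vertex ever lies on more than $d/10$ rims. Until then the current graph is thin, so a uniform sequence of $12\ell$ vertices is acceptable with probability $1-O(n^{-1/3})$, even when one entry is prescribed. Hence the next rim has a given vertex in a given place with conditional probability $(1+O(n^{-1/3}))/n$.

By comparison with binomial variables, wop we do not abort and each vertex occupies each place on $(1\pm n^{-1/5})M/n$ rims. Abort if this fails.

For $s\in\{0,1\}^M$, let $B(s)=\bigcup_jC_j^{s_j}$, where $C_j^0$ and $C_j^1$ belong to the $j$th rim. In either class, a vertex $y_i$ with $0<i<\ell$ has exactly one arc, which leaves it if $i$ is even and enters it if $i$ is odd. An apex has either one arc of each kind or none. So, for every $s$, the in- and out-degree of a vertex in $B(s)$ are at most $d/10$ and differ by at most $n^{-1/5}d$.

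\emph{Step 2: the pigeonhole.}
Give each pair outside the current graph, independently, at most one arc, choosing each direction with probability $q_0$. Call the resulting set $O$. Mark each triangle on $[n]$ independently with probability $n^\delta/D$.

Apply Lemma~\ref{packing} to $O$ and $B(s)$, with $\gamma=\delta/5$ and $\cK_0=\emptyset$. By Markov's inequality, wop its conclusion holds for at least half of all $s$. Abort if this fails, or if a vertex meets more than $3d$ arcs of $O$.

For each successful $s$, fix a complex $\mathcal M_s$ given by the lemma. It leaves at most $n^{1-\gamma/1000}d$ arcs of $O\cup B(s)$ uncovered, and there are only $e^{o(M)}$ sets of arcs of this size. So there is a family of at least $2^Me^{-o(M)}$ vectors $s$ that all leave the same set uncovered.

For two independent uniform vectors $s$ and $s'$, the probability that fewer than $M/10$ indices have $(s_j,s_j')=(0,1)$ is $e^{-\Omega(M)}$. Hence our family contains vectors $s$ and $s'$ with at least $M/10$ such indices. Fix such a pair. Call rim $j$ \emph{positive} if $(s_j,s_j')=(0,1)$, and \emph{negative} if $(s_j,s_j')=(1,0)$. The common uncovered set lies in $O\cup(B(s)\cap B(s'))$, and therefore the following holds.
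\begin{quote}
$(\dagger)$ On a positive or negative rim $j$, the complex $\mathcal M_s$ covers exactly $C_j^{s_j}$ and the complex $\mathcal M_{s'}$ covers exactly $C_j^{s_j'}$. Elsewhere the two complexes cover the same arcs.
\end{quote}

\emph{Step 3: the ladder and the switches.}
We now choose the new vertices of the ladder. For each $i<n$, we also choose a bouquet with hub $i$, called the $i$th \emph{switch}. Its hub may later be moved to $i+1$. So in this step and the next we treat $i+1$ as one of its vertices, and whenever we join its hub to a vertex $x$ we reserve the pair $\{i+1,x\}$.

The vertices are chosen one at a time. Each is uniform among the vertices that have been chosen fewer than $d$ times, and that are neither equal nor adjacent in the current graph to a vertex already in the same rung, padding triangle or bouquet.

\emph{Step 4: the collars.}
Take the polygons of the ladder and of the switches in turn. For each one, choose uniformly an unused positive rim with no vertex equal or adjacent in the current graph to a vertex of the polygon. Add the collar between them.

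\emph{Step 5: the caps.}
For each remaining positive or negative rim, choose a bouquet and add the collar. All nine vertices of the bouquet are chosen as in Step 3, with the vertices of the rim counted as already belonging to it.

These choices are always possible. Each vertex lies on at most $d/10$ rims, is chosen at most $d$ times, and occurs $O(d)$ times as a prescribed vertex. So the graph that we add has maximum degree at most $C_0d$, for a constant $C_0$, and the current graph stays thin. At most $9M+o(M)$ vertices are chosen in all, so each choice in Steps 3 and 5 has at least $n/2$ options. In Step 4, only $o(M)$ rims are used and only $O(n^{2/3}d)=o(M)$ are excluded by adjacency, so there are at least $M/20$ options. The rules ensure that no pair is used twice.

We can now define the trade. The complex $T$ consists of $\mathcal M_s$, the ladder, the complexes $\mathcal C^1$ and the bouquets at positive rims, and the complexes $\mathcal C^0$ at negative rims. The complex $T'$ consists of $\mathcal M_{s'}$, the complexes $\mathcal C^0$ at positive rims, and the complexes $\mathcal C^1$ and the bouquets at negative rims.

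By~\eqref{collar} and $(\dagger)$, $T'$ covers exactly the arcs of $T$ and $L$. Each new pair carries only one arc, so the triangles of $T$ are edge-disjoint. A triangle of $T'$ containing an arc of $L$ has two spokes as its other arcs. Thus $(T,T')$ is a trade, and it satisfies~(a).

\emph{Step 6: the signs.}
Consider the arcs of a switch and its collar that enter the hub $z$. Starting from $u_i'z$, the permutation $\pi_z$ runs through the $(\ell+1)/2$ entering spokes of one segment, and then reaches $u_{i+1}'z$. So these arcs form one cycle of $\tau_z$, of even length $4(\ell+3)/2$. Moving the hub of the $i$th switch to $i+1$ therefore changes the signs of $\tau_i$ and $\tau_{i+1}$, and no other sign.

For $i=1,\dots,n-1$ in turn, we make this move if $\tau_i$ is odd. By Lemma~\ref{signs}, $\tau_n$ is then even too, and so the trade is even.

\subsection{The spread estimate}

We describe all the possible edges outside $O$ by a fixed graph, the \emph{template}. It consists of the ladder, two versions of each switch (one for each hub), bouquets $Q_1,\dots,Q_M$ with unspecified hubs, and a collar with its own rim for every polygon. The arcs of $L$ are not included. The prescribed vertices, which lie in $[n]$, are called \emph{roots}, and the other vertices are \emph{free}.

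The construction gives images to some of the free vertices. Only the final version of each switch receives images. If rim $j$ is not chosen in Step 4, then we regard it as the rim of $Q_j$. Every edge of $A$ outside $O$ is then the image of exactly one template edge. Every triangle of $T\setminus\mathcal M_s$ is the image of a template triangle with at most one root.

The template has $O(nd)$ edges, and no edge joins two roots. Roots have degree $O(d)$, and free vertices have degree $O(1)$. A free vertex has at most one root neighbour, unless it is the apex joined to the two ends of an arc of $L$.

All probabilities below include the event that we do not abort. Suppose that we prescribe the images of $u$ free vertices, require $k$ given pairs to carry arcs of $O$, and require $k'$ given triangles to be marked. The probability of all this is at most
\begin{equation}\label{dom}
(C/n)^u(2q_0)^k(n^\delta/D)^{k'} .
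\end{equation}
To see this, multiply the conditional probabilities step by step. A rim has $u'$ prescribed entries with probability at most $2n^{-u'}$. A vertex chosen in Step 3 or 5 takes a prescribed value with probability at most $2/n$. For each polygon of Step 4 whose rim is involved, we sum over the $M$ rims that it might receive, and each is chosen with probability at most $20/M$.

\begin{Lemma}\label{estimate}
Let $\Lambda\geq1$. Let $J$ be a graph with maximum degree at most $C_0d$, such that $|N_J(x)\cap N_{J\cup L}(y)|\leq\Lambda D$ for all $x\neq y$. Let $S$ be a set of edge-disjoint triangles in $J$. Then
\[
\PP[J\subseteq A\text{ and }S\subseteq T]\leq(C\Lambda n^\delta q_0)^{e(J)}D^{-|S|}.
\]
\end{Lemma}

\begin{proof}
There are at most $4^{e(J)}$ ways to specify which edges of $J$ come from $O$ and which triangles of $S$ come from $\mathcal M_s$. Fix one, and let $J'$ and $S'$ be the remaining edges and triangles.

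A \emph{piece} is a non-empty set of template edges that is connected through free vertices. A \emph{placed piece} $P$ is a piece together with images for its free vertices that send its edges injectively into $J'$, and a choice of some of its triangles that are sent to members of $S'$. Write $u(P)$, $e(P)$ and $t(P)$ for the numbers of free vertices, edges and chosen triangles. Give $P$ the weight $w(P)=(C/n)^{u(P)}$ from~\eqref{dom}.

If our event occurs, then the preimage of $J'$ splits into placed pieces with no free vertex in common. Together they have $e(J')$ edges and $|S'|$ chosen triangles. We claim that, for every $e\geq1$,
\begin{equation}\label{pieces}
\sum_{P:\,e(P)=e}w(P)D^{t(P)}\leq e(J)\bigl(C\Lambda q_0^{1-1/\ell}\bigr)^e .
\end{equation}

Order the free vertices of a piece as follows. First come the vertices of the ladder and the bouquets, taking each rung in the order $w,w',y,y',y''$ and each hub before the rest of its bouquet. Next come the apexes. Last come the inner vertices of the segments. If some edge of a segment is missing from the piece, we order its inner vertices from both ends towards that edge, and otherwise we order them from one end to the other.

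The \emph{back-neighbours} of a free vertex are its neighbours in the piece that are roots or come earlier. Every vertex has at most two back-neighbours, except that the last vertex of a complete segment may have three. There are at most $e/\ell$ such exceptions.

We choose the images in this order, and multiply the number of options for each vertex by its weight $C/n$.
\begin{itemize}
\item A vertex with no back-neighbour has at most $n$ options, and contributes $C$.
\item A vertex with one back-neighbour has at most $C_0d$ options, and contributes $Cq_0$.
\item A vertex with at least two back-neighbours has at most $\Lambda D$ options, since their images are distinct. It contributes $C\Lambda q_0^2$.
\item The last vertex of a chosen triangle has only one option, since the members of $S$ are edge-disjoint. It contributes $C/n=Cq_0^2/D$ instead.
\end{itemize}
No vertex is the last vertex of two chosen triangles. So we gain a factor $q_0$ for every edge, apart from one edge at each exception, and a factor $1/D$ for every chosen triangle.

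We must also sum over the piece itself, and for this we treat one vertex differently. Let $y$ be the first vertex that has a back-neighbour. It is not an exception, and it is not the last vertex of a chosen triangle. Let $x$ be a back-neighbour of $y$, chosen to be a root if possible. The image of $xy$ has at most $2e(J)$ options.

If $x$ is free, then the template edge $xy$ has $O(nd)$ options, and its ends have weight $(C/n)^2$. If $x$ is a root, then it is determined by the image, the template edge has $O(d)$ options, and $y$ has weight $C/n$. In both cases we obtain $Ce(J)q_0$.

Suppose that $y$ has a second back-neighbour $x'$. If $x'$ is free, then it has no back-neighbour itself, and we choose its image among the neighbours of the image of $y$. This contributes $Cq_0$. If $x'$ is a root, then $x'\in N_L(x)$, and $x'$ is also a neighbour in $J$ of the image of $y$. In this case the template edge has only $2\Lambda D$ options, and we obtain $Ce(J)\Lambda q_0^2$ for the two edges together.

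Finally, free vertices have bounded degree. So, given $xy$, there are at most $C^e$ ways to choose the piece and its chosen triangles. This proves~\eqref{pieces}.

Let $\theta=2C\Lambda q_0^{1-1/\ell}$, with $C$ as in~\eqref{pieces}. The total weight of all possible collections of placed pieces is at most
\[
\theta^{e(J')}D^{-|S'|}\prod_P\bigl(1+w(P)D^{t(P)}\theta^{-e(P)}\bigr)\leq\theta^{e(J')}D^{-|S'|}\exp(e(J)).
\]
By~\eqref{dom}, we must multiply this by $(2q_0)^{e(J)-e(J')}(n^\delta/D)^{|S|-|S'|}$. The lemma follows, since $q_0^{-1/\ell}\leq n^{\delta/2}$ and $|S|\leq e(J)/3$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{spread}]
Let $k=\lceil3/\delta\rceil$. Lemma~\ref{estimate} applies, with $\Lambda=1$ and $S=\emptyset$, to every copy of $K_{2,k}$ or $K_{1,k}$. For $x\neq y$, the expected numbers of $k$-subsets of
\[
N_A(x)\cap N_A(y),\qquad N_A(x)\cap N_L(y),\qquad N_A(x)\cap N_R(y)
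\]
are therefore at most $(Cn^{2\delta}D)^k$, $(Cn^\delta D)^k$ and $(Cn^{1+\delta}qq_0)^k$ respectively. By Markov's inequality, with probability $1-o(1)$ these three sets have sizes at most $n^{3\delta}D$, $n^{3\delta}D$ and $n^{1+3\delta}qq_0$, for all $x\neq y$.

Condition on this event and on not aborting. Then (b) holds. For (c), let $S$ be a non-empty set that can occur in $T$, and let $J$ be the graph of its $3|S|$ edges. Then $J$ satisfies the hypotheses of Lemma~\ref{estimate} with $\Lambda=2n^{3\delta}$. Hence
\[
\PP[S\subseteq T]\leq2\bigl((Cn^{4\delta}q_0)^3/D\bigr)^{|S|}\leq(n^\eta q_0/n)^{|S|}. \qedhere
\]
\end{proof}

\section{Absorption: proof of Lemma~\ref{pool}}\label{poolsect}

We first show that an even trade can be given suitable positions with little loss of randomness.

\begin{Lemma}\label{order}
Let $\tau$ be an even permutation of a non-empty finite set $V$. Then $V$ has a partition into blocks of size at most $4$ with the following property. Any assignment of distinct positions to $V$ can be permuted within the blocks so that $\zeta\tau$ is a single cycle, where $\zeta$ is the cyclic order of the positions.
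\end{Lemma}

\begin{proof}
We use induction on $|V|$. If $\tau$ is the identity, take singletons. Otherwise we write $\tau=\tau'\theta$, where $\tau'$ is even and fixes each element of a block $V_0$. If $a,b,c$ are consecutive in a cycle of length at least $3$, we take $\theta=(a\,b\,c)$ and $V_0=\{b,c\}$. If there is no such cycle, then $\tau$ has two $2$-cycles, and we take their product $\theta=(a\,c)(b\,d)$ and $V_0=\{a,b,c,d\}$.

By induction, arrange the positions outside $V_0$ (if there are any) to suit $\tau'$. Then $\zeta\tau'$ is a single cycle on the whole of $V$, because adding a fixed point of $\tau'$ to the order merely inserts it into the cycle. Permuting the positions within $V_0$ permutes the places of these elements on that cycle. So we may make the elements moved by $\theta$ appear on it in alphabetical cyclic order. Since $(a\,b\,c)^2$ and $(a\,b\,c\,d)(a\,c)(b\,d)$ are both single cycles, so is $\zeta\tau'\theta$.
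\end{proof}

The triangles of a pool are not independent, so we cannot quote the theorem of Park and Pham~\cite{PP} directly. However, their argument only needs a lower bound on the probability of inserting a set. The following is their proof in that form.

\begin{Lemma}\label{PP}
Let $\omega$ be a random element of a finite set, and let $W(\omega)$ be a subset of a finite set $X$. Let $\mathcal F$ be a family of subsets of $X$, each of size at most $n^2$. Suppose that each $\omega$ has a family $\mathcal I(\omega)$ of subsets of $X\setminus W(\omega)$, closed under taking subsets. Suppose that each $T\in\mathcal I(\omega)$ gives an outcome $\omega+T$, such that $\omega+T$ and $T$ determine $\omega$, and
\[
W(\omega+T)=W(\omega)\cup T,\qquad\PP[\omega+T]\geq\nu^{|T|}\,\PP[\omega].
\]
Call $\omega$ \emph{good} if there is a random member $T$ of $\mathcal F\cap\mathcal I(\omega)$ with $\PP[S\subseteq T]\leq\kappa^{|S|}$ for all $S$. If $\kappa\log^2n=o(\nu)$, then the probability that $\omega$ is good but $W(\omega)$ contains no member of $\mathcal F$ is $o(1)$.
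\end{Lemma}

\begin{proof}
Let $r=\lceil\log_2n^2\rceil+1$. Colour the elements of $W(\omega)$ independently and uniformly with $r$ colours, giving classes $W_1,\dots,W_r$.

Put $\mathcal F_0=\mathcal F$. For $S\in\mathcal F_{i-1}$, let $T(S)$ be a smallest set of the form $S'\setminus W_i$, where $S'\in\mathcal F_{i-1}$ and $S'\subseteq S\cup W_i$. Ties are broken by a fixed rule. Note that $T(S)\subseteq S$. Put $T(S)$ into $\mathcal U_i$ if $|T(S)|>n^2/2^i$, and into $\mathcal F_i$ otherwise.

The union of any member of $\mathcal F_i$ with $W_1,\dots,W_i$ contains a member of $\mathcal F$, and $\mathcal F_r\subseteq\{\emptyset\}$. So if $W(\omega)$ contains no member of $\mathcal F$, then $\mathcal F_r$ is empty, and every member of $\mathcal F$ contains a member of some $\mathcal U_i$. If $\omega$ is also good, it follows that
\begin{equation}\label{cover}
\sum_{i=1}^r\ \sum_{T\in\mathcal U_i\cap\mathcal I(\omega)}\kappa^{|T|}\geq1 .
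\end{equation}

Fix $i$. Given a coloured outcome and $T\in\mathcal U_i\cap\mathcal I(\omega)$, pass to $\omega+T$ and give the elements of $T$ colour $i$. This multiplies the probability by at least $(\nu/r)^{|T|}$. It does not change $\mathcal F_{i-1}$, which depends only on $W_1,\dots,W_{i-1}$.

The new $i$th class $W_i\cup T$ contains a member of $\mathcal F_{i-1}$. Let $S^*$ be the first such member in a fixed order. The minimality of $T$ forces $T\subseteq S^*$. Now $S^*$ is determined by the new coloured outcome, and $|S^*|\leq n^2/2^{i-1}$. So, with $k=\lfloor n^2/2^i\rfloor+1$, the expectation of the $i$th inner sum in~\eqref{cover} is at most
\[
2^{2k}(r\kappa/\nu)^k\leq4r\kappa/\nu .
\]
By Markov's inequality, \eqref{cover} holds with probability at most $4r^2\kappa/\nu=o(1)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{pool}]
We apply Lemma~\ref{PP}. Let $X$ be the set of positioned triangles, and let $\mathcal F$ be the family of sets that absorb $(L,\sigma)$. The outcome $\omega$ consists of the random graph $R$ and its marks, and $W(\omega)$ is the pool.

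Let $\mathcal I(\omega)$ consist of the sets $T$ of edge-disjoint positioned triangles that use no edge of $F\cup R$, and whose union with $R$ has all codegrees at most $4nq^2$. To obtain $\omega+T$, add the edges of $T$ to $R$, mark the members of $T$, and leave all the other new positioned triangles unmarked. Then $W(\omega+T)=W(\omega)\cup T$.

The $3|T|$ new edges lie in at most $24nq^2Z^3|T|$ positioned triangles. Hence
\[
\frac{\PP[\omega+T]}{\PP[\omega]}\geq\left(\frac{q^3}{nq^2Z^3}\right)^{|T|}\left(1-\frac1{nq^2Z^3}\right)^{24nq^2Z^3|T|}\geq\nu^{|T|},
\qquad\text{where }\nu=\frac{e^{-25}q}{nZ^3}.
\]

Wop $R$ has degrees at most $2nq$ and codegrees at most $2nq^2$. We show that $\omega$ is then good. Take the random even trade of Lemma~\ref{spread}, with $F\cup R$ in place of $F$. It has a corner of $T$ at every vertex, since $L$ is spanning. Give the corners of $T$ independent uniform positions, and condition on these being distinct at each vertex, which has probability at least $1/2$. Then permute the positions as in Lemma~\ref{order}, applied to each $\tau_v$.

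The resulting set absorbs $(L,\sigma)$. It belongs to $\mathcal I(\omega)$, by parts (a) and (b) of Lemma~\ref{spread}. Each corner ends up with a position originally drawn for one of the at most four members of its block. So, given the trade, any $k$ corners have prescribed positions with probability at most $2(4/Z)^k$. By part (c), $\omega$ is good with
\[
\kappa=\frac{128\,n^\eta q_0}{nZ^3}=O(n^{-\eta}\nu).
\]
Lemma~\ref{PP} now shows that the pool contains a member of $\mathcal F$ with probability $1-o(1)$.
\end{proof}

\section{Discussion}\label{discussion}

We have found the exponent at which $G(n,m)$ begins to attain Euler's bound, but not the threshold itself. In an embedding that attains the bound, all but boundedly many edges lie in two triangles. We conjecture that this is the only obstruction, so that there is a sharp threshold at $p=\sqrt{3\log n/(2n)}$. Our argument does not reach this far, because it loses a small power of $n$ in several places.

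The proof gives no efficient way to find the embedding, since both the pigeonhole step and Lemma~\ref{PP} are non-constructive. Is there a polynomial-time algorithm that works when $p$ is much smaller than $n^{-1/3}$?

Finally, it would be interesting to know the exact genus below $m=n^{3/2}$. For $n^{4/3}\ll m\ll n^{3/2}$, most faces are quadrilaterals. One may expect the genus to be determined there by Euler's formula together with the largest possible number of triangular faces. Trades made of quadrilaterals are a natural tool for this question.

\begin{thebibliography}{99}

\bibitem{AG} D. Archdeacon and D. A. Grable, The genus of a random graph, \emph{Discrete Math.} 142 (1995), 21--37.

\bibitem{BKLO} B. Barber, D. K\"uhn, A. Lo and D. Osthus, Edge-decompositions of graphs with high minimum degree, \emph{Adv. Math.} 288 (2016), 337--385.

\bibitem{Beck} J. Beck, Roth's estimate of the discrepancy of integer sequences is nearly sharp, \emph{Combinatorica} 1 (1981), 319--325.

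\bibitem{DKP} M. Delcourt, T. Kelly and L. Postle, Clique decompositions in random graphs via refined absorption, arXiv:2402.17857.

\bibitem{DKK} C. Dowden, M. Kang and M. Krivelevich, The genus of the Erd\H os--R\'enyi random graph and the fragile genus property, \emph{Random Structures Algorithms} 56 (2020), 97--121.

\bibitem{DKS} C. Dowden, M. Kang and P. Spr\"ussel, The evolution of random graphs on surfaces, \emph{SIAM J. Discrete Math.} 32 (2018), 695--727.

\bibitem{EGJ} S. Ehard, S. Glock and F. Joos, Pseudorandom hypergraph matchings, \emph{Combin. Probab. Comput.} 29 (2020), 868--885.

\bibitem{FKNP} K. Frankston, J. Kahn, B. Narayanan and J. Park, Thresholds versus fractional expectation-thresholds, \emph{Ann. of Math.} 194 (2021), 475--495.

\bibitem{Hax} P. E. Haxell, A note on vertex list colouring, \emph{Combin. Probab. Comput.} 10 (2001), 345--347.

\bibitem{JM} Y. Jing and B. Mohar, Efficient polynomial-time approximation scheme for the genus of dense graphs, arXiv:2011.08049.

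\bibitem{JS} F. Joos and Z. Smith, Fractional clique decompositions in random hypergraphs, arXiv:2609.29943.

\bibitem{KV} J. H. Kim and V. H. Vu, Concentration of multivariate polynomials and its applications, \emph{Combinatorica} 20 (2000), 417--434.

\bibitem{MS1} C. McDiarmid and S. Saller, Classes of graphs embeddable in order-dependent surfaces, arXiv:2106.06775.

\bibitem{MS2} C. McDiarmid and S. Saller, Random graphs embeddable in order-dependent surfaces, arXiv:2108.07666.

\bibitem{MT} B. Mohar and C. Thomassen, \emph{Graphs on Surfaces}, Johns Hopkins University Press, 2001.

\bibitem{PP} J. Park and H. T. Pham, A proof of the Kahn--Kalai conjecture, \emph{J. Amer. Math. Soc.} 37 (2024), 235--243.

\bibitem{RY} G. Ringel and J. W. T. Youngs, Solution of the Heawood map-coloring problem, \emph{Proc. Nat. Acad. Sci. U.S.A.} 60 (1968), 438--445.

\bibitem{RRS} V. R\"odl, A. Ruci\'nski and E. Szemer\'edi, A Dirac-type theorem for 3-uniform hypergraphs, \emph{Combin. Probab. Comput.} 15 (2006), 229--251.

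\bibitem{RT} V. R\"odl and R. Thomas, On the genus of a random graph, \emph{Random Structures Algorithms} 6 (1995), 1--12.

\bibitem{SSS} A. Sah, M. Sawhney and M. Simkin, Threshold for Steiner triple systems, \emph{Geom. Funct. Anal.} 33 (2023), 1141--1172.

\bibitem{Sun} T. Sun, Genus embeddings of complete graphs minus a matching, arXiv:2412.16606.

\bibitem{Tran} T. Tran, The threshold for fractional clique decompositions of random hypergraphs, via matrix scaling, arXiv:2610.00924.

\end{thebibliography}

\end{document}
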